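# The Cox ring of $\overline M_{0,7}$ is finitely generated up to symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Castravet proved that the Cox ring of $\overline M_{0,6}$ is generated by three $S_6$-orbits of divisors. Braun recently proved that the Cox ring of $\overline M_{0,7}$ is not finitely generated. We prove that it is nevertheless generated by finitely many orbits of divisors under the pseudo-automorphism group, and that this group is generated by $S_7$ and two involutions. We also prove that every multisection ring of pseudoeffective divisors on $\overline M_{0,7}$ is finitely generated, and that the effective and movable cones have rational polyhedral fundamental domains.

## 1. Introduction

We work over $\mathbb C$.

### Previous results

Castravet [Ca] proved that $\operatorname{Cox}(\overline M_{0,6})$ is generated by the sections of the 25 boundary divisors and the 15 Keel–Vermeire divisors. This refined the Hassett–Tschinkel description of the effective cone. The relations were found by Bernal Guillén and Maclagan [BGM].

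For larger $n$ the known results on finite generation are negative. The ring $\operatorname{Cox}(\overline M_{0,n})$ is not finitely generated for $n\ge134$ (Castravet–Tevelev [CT2]), $n\ge13$ (González–Karu [GK]), $n\ge10$ (Hausen–Keicher–Laface [HKL]), $n\ge 8$ (Mullane [Mu]) and $n=7$ (Braun [Br]).

Building on work of Mukai, Braun shows that a triple cover of $\overline M_{0,7}$ is birational to the Hilbert square of a K3 surface. He deduces that there are infinitely many rigid extremal divisors, and that the boundary of a plane section of the pseudoeffective cone meets a conic in a Cantor set. Dutour Sikirić and Jovinelly [DJ] had found 31 new $S_7$-orbits of extremal divisors, and Braun reports more than 6000 further $S_7$-orbits of generator degrees.

### New results

Let $M=\overline M_{0,7}$. Let $\Gamma$ be its group of *pseudo-automorphisms*, the birational self-maps that are isomorphisms in codimension one. It permutes the prime divisors and acts on $\operatorname{Pic}M$. For a convex cone $C\subset\operatorname{Pic}(M)_{\mathbb R}$ put
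$$R(C)=\bigoplus_{D\in C\cap \operatorname{Pic}M}H^0(M,D)\subset \operatorname{Cox}(M).$$

**Theorem A.**

1. There are finitely many prime divisors $D_1,\dots,D_m$ on $M$ such that $\operatorname{Cox}(M)$ is generated by the sections of the divisors $\gamma(D_i)$, $\gamma\in\Gamma$.
2. There is a rational polyhedral cone $\Sigma\subset\operatorname{Eff}(M)$ such that every pseudoeffective class in $\operatorname{Pic}M$ has a $\Gamma$-translate in $\Sigma$.
3. The ring $R(C)$ is finitely generated for every cone $C$ spanned by finitely many pseudoeffective classes in $\operatorname{Pic}M$.

Part (1) extends Castravet's finiteness theorem to seven points. By Braun's theorem, $\Gamma$ cannot be replaced by a finite group. Part (3) says that non-polyhedrality is the only obstruction to finite generation.

**Theorem B.** The group $\Gamma$ is generated by $S_7$ and two involutions $s,t$. The involution $t$ is a Cremona transformation attached to the Fano plane (§4). It exchanges seven boundary divisors with seven pulled-back Keel–Vermeire divisors. The involution $s$ corresponds to a reflection attached to the six-vertex triangulation of $\mathbb{RP}^2$ (§5).

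**Corollary C.**

1. There are finitely many $\Gamma$-orbits of prime divisors $D$ with $h^0(M,D)=1$, and finitely many $\Gamma$-orbits of rational extremal rays of $\overline{\operatorname{Eff}}(M)$.
2. The group $\Gamma$ has rational polyhedral fundamental domains on $\operatorname{Eff}(M)$ and on $\overline{\operatorname{Mov}}(M)\cap\operatorname{Eff}(M)$. Thus the effective and movable cone conjectures hold for the Calabi–Yau pair $(M,\Delta)$ of §2.
3. Up to isomorphism there are finitely many varieties $\operatorname{Proj}\bigoplus_{k\ge0} H^0(M,kD)$. In particular, $M$ has finitely many small $\mathbb Q$-factorial modifications up to isomorphism.
4. The blow-up of $\mathbb P^4$ at six general points and then along the fifteen lines joining them has a finitely generated Cox ring.

The variety in (4) is the four-dimensional analogue of $\overline M_{0,6}$, which is $\mathbb P^3$ blown up at five points and ten lines.

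The proof does not list all the $D_i$, and nothing is claimed for $n\geq 8$.

### Method and credit

The triple cover is due to Braun. We give a direct derivation, because we need to locate the boundary divisors on it.

Section 5 uses Borcherds' Leech lattice method [Bor]. I recall that Mukai has lectured on the birational automorphisms of this Hilbert square, and I claim no priority for the lattice computation itself.

The movable cone conjecture is known for hyperkähler manifolds [Mar], and Gachet [Ga] studies its descent to finite quotients. The quotient occurring here has Picard number 21, whereas $M$ has Picard number 42. The general results comparing cones of Calabi–Yau pairs, such as [GLSW], assume the existence of good minimal models. In §6 we prove the required statements for $M$ unconditionally.

## 2. The triple cover

Write $\delta_{ij}$ for the 21 boundary divisors indexed by pairs, and $\delta_I$ for the 35 indexed by triples $I\subset\{1,\dots,7\}$. They generate $\operatorname{Pic}M\cong\mathbb Z^{42}$. Put $B=\sum\delta_{ij}$ and $\Delta=B/3$.

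Given numbers $c_I$, set $\lambda_{ij}=\sum_{I\ni i,j}c_I$. By Keel's relations [Ke], the assignment $\delta_I\mapsto c_I$, $\delta_{ij}\mapsto0$ defines a linear form on $\operatorname{Pic}M$ if and only if
$$\lambda_{ij}+\lambda_{kl}=\lambda_{ik}+\lambda_{jl}\quad\text{for all distinct }i,j,k,l.\tag{1}$$
Equivalently, $\lambda_{ij}=b_i+b_j$ for some numbers $b_i$.

Let $z_1,\dots,z_7$ be the coordinates of the marked points, and put $\theta_k=\sum_i z_i^k\,\partial/\partial z_i$. Let $\omega$ be the contraction of $dz_1\wedge\dots\wedge dz_7$ with $\theta_0,\theta_1,\theta_2$. The form
$$\Omega=\omega^{\otimes3}\Big/\prod_{i<j}(z_i-z_j)$$
is $\mathrm{PGL}_2$-invariant and descends to a rational tricanonical form on $M$. Along the divisor where $k$ points collide, its order is $3(k-2)-\binom k2$. Hence $\operatorname{div}\Omega=-B$.

The discrepancy of a divisorial valuation $E$ with respect to $(M,\Delta)$ is therefore $\frac13\operatorname{ord}_E\Omega$. Since $B$ has simple normal crossings, exceptional valuations have discrepancy at least $1/3$ [KM, Cor. 2.31]. Thus
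$$\operatorname{ord}_E\Omega\le0\iff E\text{ is a prime divisor on }M.\tag{2}$$

Fix a cubic $p(u)=\prod_{i=1}^3(u-a_i)$ with distinct roots. Let $S$ be the minimal resolution of the triple cover $\xi^3=p(u)p(v)$ of $\mathbb P^1\times\mathbb P^1$. This is Vinberg's K3 surface of discriminant three [Vi], [Br, §4], with symplectic form $du\wedge dv/\xi^2$. Taking root lattices to be negative definite, $\operatorname{Pic}S\cong U\oplus E_8^2\oplus A_2$, and the transcendental lattice is $T\cong A_2(-1)$.

Let $\tau$ multiply $\xi$ by a primitive cube root of unity. The six ramification curves are disjoint $(-2)$-curves on $S$. The elliptic fibration $u$ has three fibres of type $IV^*$. Their components and the section $v=a_1$ are $\tau$-invariant and span $\operatorname{Pic}(S)_{\mathbb Q}$. So $\tau$ acts trivially on $\operatorname{Pic}S$.

Put $X=S^{[2]}$ and $Y=X/\langle\tau\rangle$. The automorphism $\tau$ fixes no divisor of $X$ pointwise, so $X\to Y$ is étale in codimension one. It acts trivially on
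$$\Lambda:=\operatorname{Pic}X\cong U\oplus E_8^2\oplus A_2\oplus A_1 .$$
We denote the Beauville–Bogomolov form by $(x,y)$ and put $q(x)=(x,x)$.

**Proposition 2.1** (cf. [Br]). There is a birational map $Y\dashrightarrow M$ under which $\Omega$ pulls back to the cube of a holomorphic volume form on $X$. It identifies the prime divisors of $Y$ with the prime divisors of $M$ outside $B$.

*Proof.* For general points $(u_k,v_k,\xi_k)\in S$, $k=1,2$, put
$$x_i=\frac{\xi_2}{\xi_1}\cdot\frac{u_1-a_i}{u_2-a_i},\qquad y_i=\frac{v_2-a_i}{v_1-a_i}\qquad(i=1,2,3).$$
Then $x_1x_2x_3=y_1y_2y_3$. So the polynomials $f(Z)=\prod(Z-x_i)$ and $g(Z)=\prod(Z-y_i)$ satisfy
$$g-f=cZ(Z-z)$$
for some $c,z$. Send the pair of points to $(x_1,x_2,x_3,y_1,y_2,y_3,z)\in M_{0,7}$. This is $\tau$-invariant, and exchanging the two points inverts all seven coordinates. We obtain a map $Y\dashrightarrow M$.

Conversely, a general point of $M$ determines the rational function with zeros $x_i$, poles $y_i$ and value $1$ at $z$. It takes the value $1$ at two further points. Order them and move them to $0,\infty$. The configurations $(x_1,x_2,x_3,0,\infty)$ and $(y_1,y_2,y_3,0,\infty)$ determine $(u_1,u_2)$ and $(v_2,v_1)$. The relative scale of $x$ and $y$ determines $\xi_2/\xi_1$. So the map is birational.

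We now compute $\Omega$, writing $\doteq$ for equality up to a nonzero constant. Let $e_k$ denote the elementary symmetric functions, evaluated at $x$ unless indicated otherwise. Our configurations lie in the slice
$$h_1:=e_3(x)-e_3(y)=0,\qquad h_2:=z\bigl(e_1(x)-e_1(y)\bigr)-\bigl(e_2(x)-e_2(y)\bigr)=0.$$
On this slice, $c=e_1(x)-e_1(y)$ and
$$\theta_0h_1=cz,\qquad\theta_0h_2=-c,\qquad\theta_2h_1=ce_3,\qquad\theta_2h_2=-c(z^2-e_1z+e_2).$$
The determinant of these four entries is $-c^2f(z)$, while $\partial(h_1,h_2)/\partial(y_3,z)=-cy_1y_2$. So the contraction of $dz_1\wedge\dots\wedge dz_7$ with $\theta_0,\theta_2$ restricts to
$$\pm\, cf(z)\,\frac{dx_1\wedge dx_2\wedge dx_3\wedge dy_1\wedge dy_2}{y_1y_2}.$$
The field $\theta_1$ is tangent to the slice. Contracting with it gives
$$\omega\doteq cf(z)e_3\,\eta_x\wedge\eta_y,\qquad \eta_x=d\log\frac{x_1}{x_3}\wedge d\log\frac{x_2}{x_3}.$$

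Let $V(x)=\prod_{i<j}(x_i-x_j)$. Since $g(x_i)=cx_i(x_i-z)$ and $g(z)=f(z)$, the product of all 21 differences is $\pm V(x)V(y)c^3e_3f(z)^3$. Therefore
$$\Omega\doteq\frac{e_3(x)\,\eta_x^3}{V(x)}\cdot\frac{e_3(y)\,\eta_y^3}{V(y)}.$$
Direct substitution gives
$$\frac{e_3(x)}{V(x)}\doteq\frac{p(u_1)p(u_2)}{(u_1-u_2)^3},\qquad \eta_x\doteq\frac{(u_1-u_2)\,du_1\wedge du_2}{p(u_1)p(u_2)},$$
and likewise for $y$. Hence
$$\Omega\doteq\left(\frac{du_1\wedge dv_1\wedge du_2\wedge dv_2}{\xi_1^2\xi_2^2}\right)^{3}.$$

Thus $\Omega$ has order zero along every prime divisor of $Y$. By (2), each of these is a prime divisor of $M$ outside $B$. The kernel of the surjection $\operatorname{Pic}M\to\operatorname{Cl}Y$ is free on the contracted divisors, and it has rank $42-21=21$. So only the components of $B$ are contracted. ∎

Pushing forward to $Y$ and pulling back to $X$ defines
$$\pi:\operatorname{Pic}M\to\Lambda .$$
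Every very ample linear system on $X$ has a $\tau$-invariant member, so $\pi$ is surjective. Over $\mathbb Q$ its kernel is spanned by the $\delta_{ij}$. We write $\delta_I$ also for $\pi(\delta_I)$. These 35 classes generate $\Lambda$.

## 3. The lattice and the group

Let $\mathcal P\subset\Lambda_{\mathbb R}$ be the closed positive cone, and put
$$\mathcal M=\{x\in\mathcal P:(x,E)\ge0\text{ for all prime divisors }E\subset X\}.$$
A *root* is a lattice vector of square $-2$. A prime divisor $E\subset X$ is *negative* if $q(E)<0$. We use the following known facts about $X=S^{[2]}$.

* **(H1)** Distinct prime divisors have nonnegative product. The cone $\mathcal M$ is dual to the pseudoeffective cone, and it is a closed chamber for the group generated by reflections in roots. Its walls are the hyperplanes $E^\perp$ with $E$ negative. The class of such an $E$ is a root or twice a root. [Bou, §4], [Mar, §§6, 9]
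* **(H2)** Every pseudoeffective class has a decomposition $L=P+\sum a_iE_i$, where $P\in\mathcal M$, $a_i>0$, and the $E_i$ are prime divisors orthogonal to $P$ with negative definite Gram matrix. The decomposition is rational if $L$ is. The class $L$ is big if and only if $q(P)>0$. [Bou, §4]
* **(H3)** Every nonzero rational $H\in\mathcal M$ is semiample on some smooth projective hyperkähler model of $X$, necessarily isomorphic to $X$ in codimension one. There it defines a birational morphism if $q(H)>0$, and a fibration over a surface if $q(H)=0$. [BM, Thms. 1.2, 1.5 and §11], [Mat]
* **(H4)** A Hodge isometry of $H^2(X,\mathbb Z)$ comes from $\operatorname{Bir}X$ if and only if it preserves $\mathcal M$ and the orientation of positive three-spaces. The action of $\operatorname{Bir}X$ on $H^2$ is faithful. [Mar, Thms. 1.6, 6.18, Lemma 9.2], [Be, Prop. 10]

By (H2) and (H3), every rational pseudoeffective class on $X$ is $\mathbb Q$-effective.

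Call $H\in\mathcal M\setminus\{0\}$ an *anchor* of $L=P+\sum a_iE_i$ if $P\in\mathbb R_{\ge0}H$ and $(H,E_i)=0$ for all $i$. Every pseudoeffective $L$ has an anchor, which can be taken rational if $L$ is. If $P\ne0$, take $H=P$. If $P=0$, take the projection of an ample class to the orthogonal complement of the $E_i$. This is the ample class plus a nonnegative combination of the $E_i$, so it lies in $\mathcal M$ and has positive square.

**Lemma 3.1.** A birational self-map of $M$ lies in $\Gamma$ if and only if it multiplies $\Omega$ by a constant. The group $\Gamma$ acts on $\Lambda$ so that $\pi$ is equivariant. This action identifies $\Gamma$ with the stabilizer of $\mathcal M$ in $O(\Lambda)$.

*Proof.* A rational function with poles only on $B$ is regular on $Y$, hence constant. So $|-3K_M|=\{B\}$, and $\Gamma$ preserves $\Omega$ up to scalars. The converse follows from (2).

For a nonzero rational 4-form $\eta$ on $M$, the field $\mathbb C(X)$ is obtained from $\mathbb C(M)$ by adjoining a cube root of $\Omega/\eta^3$. So each $\gamma\in\Gamma$ lifts to $\operatorname{Bir}X$, uniquely up to powers of $\tau$. This defines the action on $\Lambda$, and it preserves $\mathcal M$.

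Suppose a lift acts trivially on $\Lambda$. Then it acts on $T$ by a rotation that is trivial on $T^*/T\cong\mathbb Z/3$. Such a rotation has order dividing 3, so the lift is a power of $\tau$ by (H4). The action is therefore faithful.

Finally, let $\gamma\in O(\Lambda)$ preserve $\mathcal M$. It acts on $\Lambda^*/\Lambda\cong\mathbb Z/6$ by a sign. Extend it to $H^2(X,\mathbb Z)$ by the same sign on $T$. By (H4), the extension comes from a birational map commuting with $\tau$. This map descends to $M$ and rescales $\Omega$. ∎

**Lemma 3.2.** We have $q(\delta_I)=-2$. For $I\neq J$, the product $(\delta_I,\delta_J)$ is $1$ if $I\cap J=\emptyset$ and $0$ otherwise.

*Proof.* In Proposition 2.1, let the first point approach a general point of the ramification curve $u=a_3$, with local parameter $\xi_1$. Then $x_3\to0$, the $y_i$ remain general, and $x_1,x_2,z$ have simple poles. So the divisor of subschemes meeting this curve has centre in $\delta_{127}$. By Proposition 2.1, it corresponds to $\delta_{127}$.

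In the same way, the curves $u=a_2$ and $v=a_3$ give $\delta_{137}$ and $\delta_{457}$. These three curves are disjoint $(-2)$-curves. Since $S_7\subset\Gamma$ acts by isometries, this proves everything except the value $a$ on disjoint triples.

For the linear form $(\delta_{123},\cdot)$ we have $\lambda_{12}=-2$, $\lambda_{45}=2a$ and $\lambda_{14}=\lambda_{25}=0$. So (1) gives $a=1$. ∎

The disjointness graph on triples is the *odd graph* $O_4$. It is 4-regular, and its automorphism group is $S_7$. Put
$$w=\tfrac12\sum_I\delta_I .$$
Then $(w,\delta_I)=1$ and $q(w)=35/2$. Since $w$ is effective and positive on its components, $w\in\mathcal M$.

We need three $S_7$-orbits of vectors $v\in\Lambda^*$. In each case $(v,\delta_I)$ equals $1$ on a set of triples, called *blocks*, and $0$ on all other triples.

* **Type F** (30 vectors). The blocks are the lines of a Fano plane on $\{1,\dots,7\}$, and
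$$6v=\sum_{\text{non-lines}}\delta_I-\sum_{\text{lines}}\delta_I .$$
* **Type D** (84 vectors). Up to $S_7$, the blocks are the ten faces of the six-vertex triangulation of $\mathbb{RP}^2$ on $\{1,\dots,6\}$. This is the unique $2$-$(6,3,2)$ design, and it contains exactly one triple from each complementary pair. We have
$$15v=-\sum_{\text{blocks}}\delta_I+4\sum_{\text{non-blocks},\ 7\notin I}\delta_I+3\sum_{7\in I}\delta_I .$$
* **Type E** (70 vectors). Up to $S_7$, the blocks are $123$, $456$ and the nine triples $ij7$ with $i\le3<j\le6$. We have
$$2v=4(\delta_{123}+\delta_{456})+2\sum_{\text{non-blocks},\ 7\in I}\delta_I-\sum_{\text{blocks},\ 7\in I}\delta_I .$$

The formulas are checked by counting neighbours in $O_4$. They give:

| type | $q(v)$ | $(v,w)$ |
|---|---|---|
| $\delta_I$ | $-2$ | $1$ |
| F | $-7/6$ | $7/2$ |
| D | $-2/3$ | $5$ |
| E | $-1/2$ | $11/2$ |

Let $\mathcal V$ be the set of these $35+30+84+70=219$ vectors, and put
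$$\Pi=\{x\in\Lambda_{\mathbb R}:(x,v)\ge0\text{ for all }v\in\mathcal V\}.$$

## 4. The involution $t$

Fix a Fano plane on $\{1,\dots,7\}$. Fix also a polarity $*$, that is, an incidence-preserving involution exchanging points and lines.

The three lines through a point $p$ divide the other six points into three pairs. Let $K_p$ be the determinant of the coefficients of the three corresponding quadratics $Q_{ab}(Z)=(Z-z_a)(Z-z_b)$. It vanishes when the pairs are in involution. So it defines a prime divisor $\mathcal K_p$, the pull-back of a Keel–Vermeire divisor under forgetting $p$. Let $\mathcal U\subset M_{0,7}$ be the complement of the seven divisors $\mathcal K_p$.

Form the $7\times7$ matrix $A(z)$ whose rows are indexed by lines and whose columns are indexed by points. The row of $\{i<j<k\}$ has the entries
$$z_j-z_k,\qquad z_k-z_i,\qquad z_i-z_j$$
in columns $i,j,k$, and zeros elsewhere. Such matrices are used for hypertrees in [CT1]. The right kernel contains $(1,\dots,1)$ and $(z_1,\dots,z_7)$.

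Let $\ell=pcd$ and $m=pef$ be two lines, and let $pab$ be the third line through $p$. Delete the rows $\ell,m$ and the columns $a,b$. Expanding along the row $pab$ gives the minor
$$\pm(z_a-z_b)\bigl(Q_{cd}(z_a)Q_{ef}(z_b)-Q_{ef}(z_a)Q_{cd}(z_b)\bigr)=\pm(z_a-z_b)^2K_p .$$
Hence $A(z)$ has rank 5 on $\mathcal U$. Up to signs and a common factor, its $5\times5$ minors are the products of the Plücker coordinates of its two kernels. So the left kernel has Plücker coordinates
$$y_{\ell m}=\pm(z_a-z_b)K_p.\tag{3}$$
These are all nonzero, so the left kernel defines seven distinct points $y_\ell\in\mathbb P^1$. Define
$$t(z)=(y_{1^*},\dots,y_{7^*}).$$

A matrix with this support is determined up to row scaling by a plane in its right kernel whose Plücker coordinates are all nonzero. It follows that $t$ is independent of the coordinate on $\mathbb P^1$. It also follows that, up to row and column scaling, $A(z)^{\mathsf T}$ is the matrix of $(y_\ell)$ for the dual plane. Hence $t$ is an involution of $\mathcal U$.

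**Proposition 4.1.** We have $t\in\Gamma$ and $t(\mathcal K_p)=\delta_{p^*}$. If $v$ is the type F vector of our Fano plane, then $t(w)=w+6v$.

*Proof.* Suppose two or three marked points collide generically at rate $\varepsilon$. Then $K_p$ stays nonzero unless the colliding set contains one point from each of its three pairs. In that case it vanishes to order one: for pairs $(\varepsilon\alpha_i,\beta_i)$, its leading term is $\varepsilon\det(1,-\beta_i,\alpha_i\beta_i)$.

So along each of the 63 prime divisors outside $\mathcal U$, the coordinates (3) have order $0$ or $1$, as follows.

| divisor | pairs $\{\ell,m\}$ of order 1 |
|---|---|
| $\delta_{ab}$ | the single pair corresponding to $ab$ in (3) |
| $\mathcal K_p$ | the three pairs of lines through $p$ |
| $\delta_I$, $I$ a triangle | the six pairs among the four lines that are not sides of $I$ |
| $\delta_n$, $n$ a line | all pairs not containing $n$ |

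In the third row, three pairs come from the factors $z_a-z_b$ with $a,b\in I$. The other three come from $K_p$, where $p$ is the unique point on no side of $I$.

In the last row, rescaling removes the vanishing, so the limit lies in $M_{0,7}$. In each of the other rows, the image of a general transverse arc meets exactly one boundary divisor, transversally. That divisor is a component of $B$ only in the first row. Hence $t^*B=B$.

It follows that the divisor of the rational function $t^*\Omega/\Omega$ is three times the ramification divisor of $t$. It is effective, so the function is constant, and $t\in\Gamma$ by Lemma 3.1. The table now shows that $t(\mathcal K_p)=\delta_{p^*}$ and that $t$ permutes the 28 triangle divisors.

The sum of the triangle classes is $w+3v$, so $t$ fixes this vector. Their orthogonal complement is $\mathbb Rv$, because a solution of (1) supported on the lines is constant on the lines. Thus $t(v)=\pm v$.

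If $t(v)=v$, then $t$ fixes $\sum_n\delta_n=w-3v$, so $\sum_p\pi(\mathcal K_p)=\sum_n\delta_n$. Pair both sides with the divisor of one line. The left side gives a nonnegative number and the right side gives $-2$, a contradiction. Hence $t(v)=-v$ and $t(w)=w+6v$. ∎

## 5. The cone $\Pi$ and the proof of Theorem B

Let $\mathrm{II}=U\oplus E_8^3$. We use two theorems about a closed chamber $\mathcal C$ of its reflection group [CS, Chs. 23, 27].

* The simple roots of $\mathcal C$ are exactly the roots having product $1$ with a certain isotropic vector, its *Weyl vector* (Conway).
* The cone $\mathcal C$ contains only countably many isotropic rays. They correspond to the Weyl vector and the deep holes of the Leech lattice (Conway–Parker–Sloane).

The orthogonal complement of $A_5$ in $E_8$ is $A_2\oplus A_1$. So we may identify $\Lambda$ with $A_5^\perp\subset\mathrm{II}$. Let $\alpha_1,\dots,\alpha_5$ be simple roots of $A_5$, let $\omega_1,\dots,\omega_5$ be the dual basis, and put $\omega_0=0$ and $\rho=\sum\omega_k$. Then
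$$q(\omega_k)=-\frac{k(6-k)}6,\quad(\rho,\omega_k)=-\frac{k(6-k)}2,\quad q(\rho)=-\frac{35}2,\quad(\omega_k,\omega_l)\le0.$$

**Lemma 5.1.** The vector $w+\rho$ is the Weyl vector of a chamber $\mathcal C$.

*Proof.* The vector is isotropic. The triples $123,456,457,467,567$ form a diagram $\widetilde D_4$ with null root
$$e=2\delta_{123}+\delta_{456}+\delta_{457}+\delta_{467}+\delta_{567}.$$
This vector is primitive, since $(e,\delta_{124})=1$.

The 18 triples meeting $\{1,2,3\}$ in one element form three hexagons, orthogonal to each other and to $\widetilde D_4$. The sum of each hexagon is isotropic, is orthogonal to $e$, and has product 6 with $w$. So it equals $e$. The roots $\alpha_1,\dots,\alpha_5,e-\sum\alpha_i$ form a fourth hexagon.

We have found 29 roots forming $\widetilde D_4+4\widetilde A_5$, each having product 1 with $w+\rho$. The root system of $e^\perp/e$ contains $D_4+4A_5$ with full rank. By the Borel–de Siebenthal classification, no larger simply laced root system contains it with full rank. So our 29 roots are a simple system for the roots orthogonal to $e$.

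They are therefore the walls through $e$ of some chamber $\mathcal C$. Since they span $e^\perp$ over $\mathbb Q$, the Weyl vector of $\mathcal C$ is $w+\rho+ae$ for some $a$. Its square is $12a$, so $a=0$. ∎

**Lemma 5.2.** We have $\Pi=\mathcal C\cap\Lambda_{\mathbb R}\subset\mathcal M$. Distinct vectors of $\mathcal V$ have nonnegative product. If $v$ has type D then $3v\in\Lambda$, and if $v$ has type E then $2v$ is a root of $\Lambda$.

*Proof.* The $\alpha_i$ and the $\delta_I$ are simple roots of $\mathcal C$. Write any other simple root as $v+\mu$, with $v\in\Lambda^*$ and $\mu\in A_5^*$. Distinct simple roots have nonnegative product. So $\mu$ is a nonnegative integral combination of the $\omega_k$, and the numbers $c_I=(v,\delta_I)$ are nonnegative integers. Moreover
$$q(v)=-2-q(\mu),\qquad (v,w)=1-(\mu,\rho)>0.$$

If $q(v)\ge0$, then $v\in\mathcal P$, and it imposes no condition on $\mathcal P$. Otherwise $q(\mu)>-2$, which forces $\mu=\omega_k$ for some $0\le k\le5$. Then
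$$\sigma:=\sum_I c_I=2(v,w)\in\{2,7,10,11\}.$$

Write $\lambda_{ij}=b_i+b_j$ as in (1). Summing over pairs gives $\sum b_i=\sigma/2$. Each $2b_i$ is an integer, and
$$5b_i+\sigma/2=\sum_{j\ne i}\lambda_{ij}=2\sum_{I\ni i}c_I .$$
Hence $b_i\equiv-\sigma/2\pmod 2$. If some $b_i=-a$ is negative, then all the others are at least $a$, so $\sigma/2\ge5a$. These conditions leave the following cases, up to permutation.

* If $\sigma=2$, there is no solution.
* If $\sigma=7$, all $b_i$ equal $\frac12$. Every pair lies in exactly one block, so $v$ has type F.
* If $\sigma=10$, then $b=(1,\dots,1,-1)$. The blocks form a $2$-$(6,3,2)$ design, so $v$ has type D.
* If $\sigma=11$, then $b=(\frac12,\dots,\frac12,\frac52)$. Each pair in $\{1,\dots,6\}$ lies in one block. Each $i\le6$ lies in three blocks containing 7, hence in exactly one other block. So $v$ has type E.

Conversely, let $v\in\mathcal V$. Since $\mathrm{II}$ is unimodular, $v+\omega_k\in\mathrm{II}$ for some $k$. Evenness and the table in §3 force $k\in\{1,5\}$ for type F, $k\in\{2,4\}$ for type D, and $k=3$ for type E. In each case $v+\omega_k$ is a root having product 1 with $w+\rho$, so it is simple. The assertions on $3v$ and $2v$ follow. For distinct $v,v'\in\mathcal V$ we also get $(v,v')\ge-(\omega_k,\omega_{k'})\ge0$.

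We have shown that $\Pi\cap\mathcal P=\mathcal C\cap\Lambda_{\mathbb R}$. The vector $w$ is interior to both $\Pi$ and $\mathcal P$. If $\Pi\not\subset\mathcal P$, the interior of $\Pi$ would meet $\partial\mathcal P$ in a nonempty open set. Then $\mathcal C$ would contain uncountably many isotropic rays. So $\Pi\subset\mathcal P$.

Finally, no root hyperplane of $\Lambda$ meets the interior of $\Pi$, and $w\in\mathcal M$. So $\Pi\subset\mathcal M$ by (H1). ∎

For $v\in\mathcal V$, the vector
$$m_v=w-\frac{(w,v)}{q(v)}\,v$$
is orthogonal to $v$ and has positive product with all other vectors of $\mathcal V$. So every $v\in\mathcal V$ defines a facet of $\Pi$.

Let $v$ have type D. The reflection
$$s(x)=x+3(x,v)v$$
preserves $\Lambda$ and fixes $m_v$. A root of $\Lambda$ orthogonal to $m_v$ has constant sign on $\Pi$, so it would be proportional to $v$. This is impossible, since $-2/q(v)=3$ is not a rational square. Thus $m_v$ is interior to $\mathcal M$, and $s$ preserves $\mathcal M$. By Lemma 3.1, $s$ is an involution in $\Gamma$. It satisfies $s(w)=w+15v$.

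Put $\Gamma_0=\langle S_7,s,t\rangle$.

**Proposition 5.3.** Let $x\in\mathcal M$ be rational or satisfy $q(x)>0$. Then some $\Gamma_0$-translate of $x$ lies in $\Pi$.

*Proof.* The function $\gamma\mapsto(\gamma x,w)$ attains a minimum on $\Gamma_0$. If $x$ is rational, this is because its values are nonnegative with bounded denominators. If $q(x)>0$, it is because only finitely many vectors in $\frac12\Lambda$ have square $35/2$ and bounded product with $x$.

Let $y=\gamma x$ attain the minimum. Then $(y,\gamma'w-w)\ge0$ for all $\gamma'\in\Gamma_0$. Taking for $\gamma'$ the $S_7$-conjugates of $t$ and $s$ gives $(y,v)\ge0$ for types F and D. The remaining vectors of $\mathcal V$ are multiples of roots and are positive on $w$. So they are nonnegative on all of $\mathcal M$. ∎

**Proof of Theorem B.** It remains to show that $\Gamma=\Gamma_0$. Let $\gamma\in\Gamma$. By Proposition 5.3 we may assume that $\gamma w\in\Pi$.

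Every isometry of $\Lambda$ extends to $\mathrm{II}$, by a sign on $A_5$. So $\Pi$ and $\gamma\Pi$ are both closed chambers of the arrangement cut on $\mathcal P$ by the roots of $\mathrm{II}$ outside $A_5$. The point $\gamma w$ is interior to $\gamma\Pi$ and lies in $\Pi$. Hence $\gamma\Pi=\Pi$.

Each vector of $\mathcal V$ is primitive in $\Lambda^*$, because it has product 1 with some $\delta_I$. So $\gamma$ permutes $\mathcal V$, and in particular the vectors $\delta_I$ of square $-2$. Since $\operatorname{Aut}O_4=S_7$, Lemma 3.1 gives $\gamma\in S_7$. ∎

## 6. Finite generation over polyhedral cones

A *model* is a normal projective $\mathbb Q$-factorial variety $W$ with a birational contraction $\varphi:M\dashrightarrow W$. Put $\Delta_W=\varphi_*\Delta$. Then $K_W+\Delta_W\sim_{\mathbb Q}0$. The discrepancies of $(W,\Delta_W)$ are again $\frac13\operatorname{ord}_E\Omega$, so this pair is klt. Pull-backs under birational contractions are defined through a common resolution.

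Call an $\mathbb R$-divisor $D$ on $W$ *admissible* if its coefficients outside $\operatorname{Supp}\Delta_W$ are nonnegative. For such $D$ and small $\varepsilon>0$,
$$(W,\Delta_W+\varepsilon D)\text{ is klt with effective boundary},\qquad K_W+\Delta_W+\varepsilon D\sim_{\mathbb R}\varepsilon D.\tag{4}$$
One $\varepsilon$ works for any polytope of admissible divisors.

Both $\delta_{ij}$ and $-\delta_{ij}$ are admissible. This is what lets us control the 21 directions that are invisible on $X$. Averaging an effective divisor over $\langle\tau\rangle$ and descending it to $M$ gives:

$(\ast)$ *Every rational class on $M$ whose image under $\pi$ is pseudoeffective is represented by an admissible $\mathbb Q$-divisor.*

We use the following results for $\mathbb Q$-factorial klt pairs $(W,\Theta)$, with $W$ projective.

* **(M1)** In dimension four, $(W,\Theta)$ has a log minimal model or a Mori fibre space over any base. Real coefficients are allowed. (Shokurov; see [Bi1, Cor. 1.2].)
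* **(M2)** In a rational polytope of klt boundaries, those for which $K_W+\Theta$ is nef over a given base form a rational polytope. (Shokurov; see [Bi2, Prop. 3.2].)
* **(M3)** Suppose $\Theta$ is rational and $K_W+\Theta$ is nef. Then $K_W+\Theta$ is semiample if $\Theta$ is big [BCHM, Cor. 3.9.2]. It is also semiample if its nef dimension is at most three ([Am], together with threefold log abundance).

A nef divisor on a fourfold has nef dimension at most three as soon as a curve of degree zero passes through a general point.

**Lemma 6.1.** Let $L$ be a rational pseudoeffective class on $X$ that is not big. Let $Z\subset X$ be closed of codimension at least two. Through a general point of $X$ there is a complete irreducible curve $C\subset X\setminus Z$ with $L\cdot C=0$.

*Proof.* Write $L=P+\sum a_iE_i$, so that $q(P)=0$. Take the rational anchor $H$ constructed in §3. By (H3), after changing the hyperkähler model and enlarging $Z$, we may assume that $H$ defines a morphism $f$ on $X$. Recall the Fujiki relation
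$$abcd=(a,b)(c,d)+(a,c)(b,d)+(a,d)(b,c).$$

Suppose $P\ne0$. Then $H=P$, and $E_i\cdot H^2\cdot A=0$ for ample $A$. So a general fibre of $f$ is a surface that misses the $E_i$ and meets $Z$ in a finite set. Take a curve in this fibre that passes through the given point and avoids that finite set.

Suppose $P=0$. Then $f$ is birational and $E_i\cdot H^3=0$. So $f(Z\cup\bigcup E_i)$ has codimension at least two. Take the strict transform of a general complete intersection curve through the image of the given point. ∎

**Proposition 6.2.** Every nef $\mathbb Q$-divisor $D$ on a model $W$ is semiample.

*Proof.* The class $L=\pi(\varphi^*D)$ is pseudoeffective. By $(\ast)$ we may assume that $D$ is admissible.

Suppose $L$ is big. Choose an effective ample $\mathbb Q$-divisor $A$ on $M$ so small that $L-\pi(A)$ is big. By $(\ast)$ we may assume that $D=\varphi_*A+D'$ with $D'$ admissible. For small $\varepsilon$, the boundary in (4) is then at least $\varepsilon\varphi_*A$, so it is big. Apply (M3).

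Suppose $L$ is not big. By Proposition 2.1, outside a closed set $Z$ of codimension at least two, $X\dashrightarrow M$ is an étale morphism into the domain of definition of $\varphi$. The composite $h:X\setminus Z\to W$ is dominant and generically finite, and $h^*D\sim_{\mathbb Q}L|_{X\setminus Z}$. The images of the curves of Lemma 6.1 are $D$-trivial curves through general points of $W$. So $D$ has nef dimension at most three. Apply (4) and (M3). ∎

We record a relative consequence. Let $W\to Z$ be a morphism to a normal projective variety, and let $D$ be admissible and nef over $Z$.

If $D$ is rational, apply the cone theorem and the bound on lengths of extremal rays to (4). They show that $D$ plus the pull-back of a sufficiently ample divisor on $Z$ is nef. By Proposition 6.2, this sum is semiample.

If $D$ is real, (M2) writes it as a convex combination of rational admissible divisors that are nef over $Z$. Hence in all cases there is a contraction $g:W\to Z_0$ over $Z$ with
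$$D\sim_{\mathbb R}g^*A,\qquad A\text{ ample over }Z.\tag{5}$$

A *nef model* of a divisor $D$ over $Z$ is a birational contraction $\psi:W\dashrightarrow W'$ of models over $Z$ such that $\psi_*D$ is nef over $Z$ and $D\ge\psi^*\psi_*D$. Fix $\psi$ and a rational polytope of admissible divisors. By (M2), the divisors in it for which $\psi$ is a nef model form a rational polytope.

The next argument follows Shokurov and [BCHM, Lemma 7.1].

**Proposition 6.3.** Let $W\to Z$ be as above, and let $Q$ be a rational polytope of admissible divisors on $W$. There are finitely many birational contractions such that every $D\in Q$ that is pseudoeffective over $Z$ has one of them as a nef model over $Z$.

*Proof.* We use induction on $\dim Q$, for all $W$ and $Z$ at once. The case of a point follows from (4) and (M1). By compactness, it suffices to treat a neighbourhood in $Q$ of a divisor $D_0$ that is pseudoeffective over $Z$.

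By (4) and (M1), $D_0$ has a nef model $\psi$ such that $D_0-\psi^*\psi_*D_0$ has positive coefficient along every contracted divisor. Hence $D\ge\psi^*\psi_*D$ for $D$ near $D_0$. For such $D$, the negativity lemma shows that composing $\psi$ with a nef model of $\psi_*D$ gives a nef model of $D$. Replace $Q$ by $\psi_*Q$. If its dimension drops, we are done by induction. So we may assume that $D_0$ is nef over $Z$.

Write $D_0\sim_{\mathbb R}g^*A$ with $g:W\to Z_0$, as in (5). Apply the induction hypothesis over $Z_0$ to the proper faces of $Q$. We obtain finitely many maps $\psi_k$ over $Z_0$. Let $Q_k\subset Q$ be the rational polytope on which $\psi_k$ is a nef model over $Z_0$.

For each vertex $D'$ of $Q_k$, the divisor $\psi_{k*}D'$ becomes nef after adding the pull-back of an ample divisor on $Z_0$. Since $A$ is ample over $Z$, the divisor $\psi_{k*}(D'+aD_0)$ is nef over $Z$ for all large $a$. Also $\psi_k^*\psi_{k*}D_0=D_0$. So there is $\varepsilon_0>0$ such that $\psi_k$ is a nef model over $Z$ of
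$$D=(1-\varepsilon)D_0+\varepsilon D'$$
for all $k$, all $D'\in Q_k$ and all $0\le\varepsilon\le\varepsilon_0$.

Every $D\ne D_0$ in $Q$ near $D_0$ has this form, with $0<\varepsilon\le\varepsilon_0$ and $D'$ in a proper face of $Q$. If $D$ is pseudoeffective over $Z$, then $D'$ is pseudoeffective over $Z_0$. So $D'$ lies in some $Q_k$, and $\psi_k$ is a nef model of $D$ over $Z$. ∎

**Theorem 6.4.** Let $F\subset\overline{\operatorname{Eff}}(X)$ be a rational polyhedral cone. Then
$$\Sigma_F=\pi^{-1}(F)\cap\overline{\operatorname{Eff}}(M)$$
is a rational polyhedral cone contained in $\operatorname{Eff}(M)$, and $R(\Sigma_F)$ is finitely generated. The cone $\Sigma_F\cap\overline{\operatorname{Mov}}(M)$ is also rational polyhedral.

*Proof.* By $(\ast)$, the cone $\pi^{-1}(F)$ is spanned by the classes of finitely many admissible $\mathbb Q$-divisors. Apply Proposition 6.3 to their convex hull, with $Z$ a point. It shows that $\Sigma_F$ is a finite union of rational polyhedral cones $C_k$, each having a common nef model $\psi_k:M\dashrightarrow W_k$. Since $\Sigma_F$ is convex, it is rational polyhedral. After subdividing, we may assume that the $C_k$ are simplicial.

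For an integral divisor $D$ with class in $C_k$, the inequality $D\ge\psi_k^*\psi_{k*}D$ gives
$$H^0(M,D)=H^0(W_k,\psi_{k*}D).$$
The divisor $\psi_{k*}D$ is semiample by Proposition 6.2. In particular $C_k\subset\operatorname{Eff}(M)$.

So a Veronese subring of finite index in the domain $R(C_k)$ is the multisection ring of finitely many base point free divisors on $W_k$. That ring is finitely generated by Zariski's theorem [HK, Lemma 2.8]. Hence $R(C_k)$ is finitely generated [ADHL, §1.1.2]. These finitely many rings span $R(\Sigma_F)$.

Finally, on $C_k$ the negative part of the divisorial Zariski decomposition of $D$ is $D-\psi_k^*\psi_{k*}D$. So $C_k\cap\overline{\operatorname{Mov}}(M)$ is cut out in $C_k$ by rational linear equations. The last assertion follows. ∎

## 7. Proofs of Theorem A and Corollary C

For a rational polyhedral cone $F\subset\mathcal M$, let $F^+$ be the cone spanned by $F$ and the negative prime divisors orthogonal to some nonzero element of $F$. It contains every pseudoeffective class that has an anchor in $F$.

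**Lemma 7.1.** The cone $F^+$ is rational polyhedral.

*Proof.* A prime divisor is nonnegative on $F$. If it is orthogonal to a nonzero element of $F$, it is therefore orthogonal to the primitive generator $H$ of an extremal ray of $F$.

Fix such an $H$. Consider the lattice $H^\perp$ if $q(H)>0$, and $H^\perp/\mathbb ZH$ if $q(H)=0$. It is negative definite, so it has finitely many vectors of square $-2$ or $-8$. Distinct negative prime divisors have distinct images in it, because their product is nonnegative. So only finitely many of them are orthogonal to $H$. ∎

**Proof of Theorem A.** Put
$$\Sigma=\pi^{-1}(\Pi^+)\cap\overline{\operatorname{Eff}}(M).$$
By Lemma 7.1 and Theorem 6.4, this is a rational polyhedral cone in $\operatorname{Eff}(M)$, and $R(\Sigma)$ is finitely generated.

Let $D$ be a pseudoeffective class on $M$ that is rational or big. Then $\pi(D)$ has an anchor that is rational or has positive square. By Proposition 5.3, some $\gamma\in\Gamma$ moves this anchor into $\Pi$. Then $\gamma D\in\Sigma$. This proves (2), and also shows that $\Gamma\Sigma$ contains the big cone.

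Choose finitely many homogeneous generators of $R(\Sigma)$, and let $D_1,\dots,D_m$ be the prime components of their divisors. Each $\gamma\in\Gamma$ lifts to an automorphism of $\operatorname{Cox}(M)$ that sends a section with divisor $D$ to a section with divisor $\gamma(D)$. Therefore $R(\gamma\Sigma)$ lies in the algebra generated by the sections of the $\gamma(D_i)$. By (2), every graded piece of $\operatorname{Cox}(M)$ lies in some $R(\gamma\Sigma)$. This proves (1).

For (3), apply Theorem 6.4 to $F=\pi(C)$. The cone $C$ is a rational polyhedral subcone of $\Sigma_F$, so $R(C)$ is finitely generated by Gordan's lemma. ∎

**Proof of Corollary C.**

(1) Let $D$ be prime with $h^0(M,D)=1$. Its section is a scalar multiple of a monomial in the generators of Theorem A(1), so $D$ is one of the $\gamma(D_i)$. By Theorem A(2), every rational extremal ray of $\overline{\operatorname{Eff}}(M)$ is a translate of an extremal ray of $\Sigma$.

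(2) We use Looijenga's theorem [Lo, Prop. 4.1, Application 4.14]. Let a group of lattice automorphisms preserve an open convex cone $C$ containing no line. Let $C_+$ be the convex hull of the rational points of $\overline C$. If the translates of a rational polyhedral cone in $C_+$ cover $C$, then they cover $C_+$, and there is a rational polyhedral fundamental domain on $C_+$.

Apply this first to the big cone and $\Sigma$. It gives $\operatorname{Eff}(M)=\Gamma\Sigma$ and the first fundamental domain. Then apply it to the interior of the movable cone and to $\Sigma\cap\overline{\operatorname{Mov}}(M)$, which is rational polyhedral by Theorem 6.4.

(3) We may assume that $D\in\Sigma$. Then $D$ lies in the relative interior of a face of one of the cones $C_k$ from the proof of Theorem 6.4. The semiample divisors on $W_k$ coming from that relative interior all contract the same curves, so they have the same $\operatorname{Proj}$. There are finitely many such faces.

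(4) Let $W$ be this blow-up. In Kapranov's construction, the morphism $M\to W$ contracts exactly the twenty divisors $\delta_I$ with $7\notin I$. By Lemma 3.2, their classes span a negative definite lattice $A_2^{10}$, and their sum $G$ has product $-1$ with each of them. Their orthogonal complement in $\Lambda$ has rank one. Let $F$ be the intersection of its real span with $\mathcal M$.

Let $D$ be the strict transform on $M$ of a prime divisor of $W$. For a large integer $a$, the class $\pi(D+aG)$ has negative product with all twenty $\delta_I$. So they all occur among the $E_i$ in its decomposition (H2), and its anchor lies in $F$. Thus $D+aG\in\Sigma_{F^+}$.

The image of the push-forward homomorphism $R(\Sigma_{F^+})\to\operatorname{Cox}(W)$ therefore contains the section of every prime divisor, so the homomorphism is surjective. Its source is finitely generated by Lemma 7.1 and Theorem 6.4. ∎
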